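\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{col}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Permutation models with polylogarithmic defect]{Strongly convergent permutation models with polylogarithmic defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

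\begin{abstract}
Every virtually special group has actions on $N\to\infty$ points whose permutation representations converge strongly to the regular representation once an invariant subspace of dimension $(\log N)^{O(1)}$ is removed. For a product of $k\ge 2$ nonabelian free groups, the optimal dimension is $(\log N)^{k-2+o(1)}$. Consequently, in every dimension $n\geq 2$ there are closed hyperbolic manifolds of volume tending to infinity with only polylogarithmically many eigenvalues below $(n-1)^2/4-o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

Unitary representations $\pi_m$ of a countable group $\Gamma$ \emph{converge strongly} if $\|\pi_m(x)\|\to\|\lambda(x)\|$ for all $x\in\C[\Gamma]$, where $\lambda$ is the left regular representation. Applications to spectral gaps of graphs and manifolds \cite{BC,HM} need the $\pi_m$ to be permutation representations with the constants removed. A group admitting such a sequence is called \emph{purely permutation field} (PPF). Free groups \cite{BC} and limit groups \cite{LM} are PPF.

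Much more is known for general unitary representations. Every group that virtually embeds in a right-angled Artin group has strongly convergent finite-dimensional representations \cite{MT}. Toeplitz--Pimsner methods \cite{GKMP,GK} provide such representations with finite image. These theorems have no PPF analogue: writing $\F$ for the free group of rank two, Magee showed that $\F\times\F\times\F$ is not PPF \cite[Proposition 2.7]{Mag}.

One therefore has to remove more than the constants, and the question is how much. The obvious action of $\F^k$, on a product of $k$ sets of equal size with $N$ points in all, forces one to remove at least $N^{1-1/k}$ dimensions (compare \cite[Section 6.2.3]{BLSa}). We show that a power of $\log N$ suffices for all virtually special groups, and we find the optimal power for $\F^k$.

Let $X_m$ be finite $\Gamma$-sets with $N_m=|X_m|\to\infty$. We call $(X_m)$ a \emph{permutation model with defect} $d_m=o(N_m)$ if
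\begin{enumerate}
\item each $g\ne e$ fixes $o(N_m)$ points of $X_m$; and
\item there are invariant subspaces $V_m\subset\ell^2(X_m)$ of codimension at most $d_m$ on which the permutation representations converge strongly.
\end{enumerate}
The \emph{defect exponent} $\kappa(\Gamma)\in[0,\infty]$ is the infimum of the $\alpha\geq0$ for which there is a model with $d_m\le(\log N_m)^{\alpha+o(1)}$. When finite, the infimum is attained, by a diagonal argument.

\begin{thm}\label{thm: main}
Let $k\ge2$. Suppose that a finite index subgroup of $\Gamma$ embeds in the right-angled Artin group of a finite $k$-colourable graph. Then
\[
\kappa(\Gamma)\le k-2.
\]
Equality holds if $\Gamma$ contains $\F^k$. In particular $\kappa(\F^k)=k-2$.
\end{thm}

Thus $\kappa$ is finite for all virtually compact special groups \cite{HW1}, which include the cubulated hyperbolic groups \cite{Ago}, and for all finitely generated Coxeter groups \cite{HW2}. The equality in Theorem \ref{thm: main} comes from the following quantitative form of Magee's obstruction. Let $a_i,b_i$ be the free generators of the $i$th factor of $\F^k$ and put $\mu_i=\frac14(a_i+a_i^{-1}+b_i+b_i^{-1})$. By Kesten's formula, $\|\lambda(\mu_i)\|=\sqrt3/2<9/10$.

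\begin{thm}\label{thm: lower}
Let $k\ge3$ and let $N$ be large enough in terms of $k$. For every action of $\F^k$ on a set $X$ of $N$ points, some $\mu_i$ has at least $(\frac13\log N)^{k-2}$ eigenvalues in $[9/10,1]$ on $\ell^2(X)$.
\end{thm}

Permutation models are covering spaces, so Theorem \ref{thm: main} has consequences for the Laplacian on functions. Write $\lambda_0(\widetilde M)$ for the bottom of the $L^2$-spectrum of the universal cover of $M$.

\begin{col}\label{col: covers}
Let $M$ be a closed connected Riemannian manifold whose fundamental group is nonamenable and has finite defect exponent $\kappa$. Then there are connected finite covers $M_m$, converging to $\widetilde M$ in the Benjamini--Schramm sense, and numbers $\varepsilon_m\to0$, such that $M_m$ has at most $(\log\vol M_m)^{\kappa+o(1)}$ Laplace eigenvalues below $\lambda_0(\widetilde M)-\varepsilon_m$.
\end{col}

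Closed arithmetic hyperbolic manifolds of simplest type exist in every dimension, and their fundamental groups virtually embed in finitely generated right-angled Artin groups \cite{BHW,HW1}. We obtain the following.

\begin{col}\label{col: hyperbolic}
Let $n\ge2$ and let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type. There are a constant $C$ and connected finite covers $M_m$, with $\vol M_m\to\infty$, having at most $(\log\vol M_m)^C$ eigenvalues below $(n-1)^2/4-o(1)$.
\end{col}

The threshold is optimal, since for $\varepsilon>0$ the number of eigenvalues below $(n-1)^2/4+\varepsilon$ is linear in the volume. The main interest is in $n\ge4$. There even congruence covers have exceptional spectrum, because $n-2<(n-1)^2/4$ belongs to the automorphic spectrum \cite{BLS}. The earlier counting bounds known to us in these dimensions are density estimates in the style of Sarnak--Xue \cite{SX}, which give a power of the volume.

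\subsection*{Remarks to the reader}
We do not prove that any new group is PPF, and we obtain no lower bound on $\lambda_1(M_m)$. In particular we do not settle whether $\lambda_1$ can tend to $(n-1)^2/4$ in dimensions $n\ge4$. Theorem \ref{thm: lower} shows that no result valid for all virtually special groups can have bounded defect.

The proof of Theorem \ref{thm: main} has three parts. First, we twist a product of actions of $\F$ by random phases and show that outliers have exponentially small probability (Proposition \ref{prop: twist}). The key is a sampling argument in the mod $p$ homology cover (Lemma \ref{lem: ball}), which takes the place of path counting. Second, we apply this estimate twice, building an abelian fibre shared by all $k$ factors, and divide by a cyclic symmetry. Third, Toeplitz exactness reduces right-angled Artin groups to products of virtually free groups.

The third part is the argument of \cite[Lemma 2.3]{GKMP} and \cite{GK}, run with several stable letters at once. Random signings of graphs go back to Bilu--Linial \cite{BL}. For the adjacency operator of a single graph, expansion of large abelian lifts is studied in \cite{ACKM,JMOPT}, and \cite{ACKM} also shows that such lifts cannot expand beyond exponential size. The use of a cyclic group acting irreducibly on the fibre is borrowed from Alon--Lubotzky--Wigderson \cite{ALW}. Haagerup's inequality is used for strong convergence in \cite{LM}, and the Cauchy--Schwarz step in Lemma \ref{lem: ball} is a variant of Herz's majorization principle. The passage to manifolds through the heat kernel follows \cite{HMN}.

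\section{Preliminaries and Notations}

Groups are countable and eigenvalues are counted with multiplicity. We write $\F=\langle a,b\rangle$, with word length $|g|$, and $B_R=\{g\in\F:|g|\le R\}$. For a finite set $Y$, $\ell^2_0(Y)$ is the orthogonal complement of the constants.

\begin{defn}
A sequence of unitary representations $\pi_m$ of $\Gamma$ is \emph{asymptotically tempered} if $\limsup_m\|\pi_m(x)\|\le\|\lambda(x)\|$ for all $x\in\C[\Gamma]$. Homomorphisms $\phi_m:\Gamma\to\Gamma_m$ \emph{converge strongly} if the representations $\lambda_{\Gamma_m}\circ\phi_m$ do.
\end{defn}

\begin{rmk}\label{rmk: basic}
We use three standard observations.
\begin{enumerate}
\item An asymptotically tempered sequence defines a $\ast$-homomorphism from $C_r^\ast(\Gamma)$ into each norm ultraproduct. So the defining inequality also holds with matrix coefficients.
\item In the definition of a permutation model, it is enough that $(V_m)$ be asymptotically tempered. Indeed, the normalized traces on $V_m$ converge to the canonical trace, whose faithfulness gives the lower bound on norms.
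\item Suppose $\pi_m$ is random, and $\Prob(\|\pi_m(x)\|\ge\|\lambda(x)\|+\varepsilon)\to0$ for all $x$ and all $\varepsilon>0$. Then some sequence of outcomes is asymptotically tempered. This follows by diagonalizing over the $x$ with coefficients in $\mathbb Q[i]$, which are $\ell^1$-dense.
\end{enumerate}
\end{rmk}

\begin{defn}
A sequence $(Y_m)$ of finite $\F$-sets is \emph{optimal} if $|Y_m|\to\infty$ and the representations $\ell_0^2(Y_m)$ are asymptotically tempered.
\end{defn}

The following known results will be used.

\begin{thm}\label{thm: known}
\leavevmode
\begin{enumerate}
\item \cite{BC} There is an optimal sequence with $|Y_m|=m$ in which each $g\neq e$ has $o(m)$ fixed points.
\item \cite{Haa} If $f\in\C[\F]$ is supported in $B_R$, then $\|\lambda(f)\|\le(R+1)^2\|f\|_2$.
\item \textup{(See \cite{BO,GKMP}.)} If $\phi_m:G\to G_m$ converge strongly and $U$ is an exact group, for instance a virtually free group, then $\mathrm{id}\times\phi_m:U\times G\to U\times G_m$ converge strongly.
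\item \cite{Lin} There is a constant $C_0$ such that, for every prime $q$, each nonzero residue class modulo $q$ contains a prime $p\le q^{C_0}$.
\item \cite{Wie} If the centre of a finite group $Q$ has index at most $t$, then $|[Q,Q]|\le t^{1+\log_2t}$.
\end{enumerate}
\end{thm}

We also need Toeplitz exactness, in its form for the operator-valued semicircular families of \cite{Shl}.

\begin{thm}[{\cite[Corollary 1.4]{GK}}]\label{thm: toeplitz}
For $m\in\N\cup\{\infty\}$, let $\mathbf x_m$ be a tuple in a unital $C^\ast$-algebra $A_m$, with $\mathbf x_\infty$ generating $A_\infty$. Let $\mathbf s_m$ be the $A_m$-valued semicircular family with covariance matrix $(\eta_{m,vw})_{v,w}$. Suppose that
\[
\|P(\mathbf x_m)-\eta_{m,vw}(Q(\mathbf x_m))\|\to\|P(\mathbf x_\infty)-\eta_{\infty,vw}(Q(\mathbf x_\infty))\|
\]
for all $v,w$ and all $\ast$-polynomials $P,Q$. Then $\|P(\mathbf x_m,\mathbf s_m)\|\to\|P(\mathbf x_\infty,\mathbf s_\infty)\|$ for every $\ast$-polynomial $P$.
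\end{thm}

Next we fix notation for abelian lifts.

\begin{defn}\label{defn: lifts}
Let $Y$ be a finite $\F$-set. Its Schreier graph has edge set $E(Y)=\{a,b\}\times Y$, where $(s,y)$ goes from $y$ to $sy$. For a finite abelian group $A$ and a map $c:E(Y)\to A$, the \emph{lift} $Y\times_cA$ is the set $Y\times A$ with the action
\[
s(y,v)=(sy,\,v+c(s,y)),\qquad s\in\{a,b\}.
\]
For a prime $p$, put $\mathbf e_p(t)=\exp(2\pi it/p)$. A map $\theta:E(Y)\to\Z/p$ defines the \emph{twisted representation} $\rho_\theta$ of $\F$ on $\ell^2(Y)$ by
\[
\rho_\theta(s)\delta_y=\mathbf e_p(\theta(s,y))\,\delta_{sy},\qquad s\in\{a,b\}.
\]
\end{defn}

If $A$ is a vector space over $\Z/p$, the orthogonal vectors $\sum_v\mathbf e_p(-\chi(v))\delta_{(y,v)}$ give the Fourier decomposition
\begin{equation}\label{eqn: fourier}
\ell^2(Y\times_cA)\cong\bigoplus_{\chi\in\Hom(A,\Z/p)}\rho_{\chi\circ c}.
\end{equation}
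A tensor product of $k$ representations of $\F$ will always be regarded as a representation of $\F^k$.

\begin{lem}\label{lem: permanence}
\leavevmode
\begin{enumerate}
\item If $H\le\Gamma$, then $\kappa(H)\le\kappa(\Gamma)$, with equality if $H$ has finite index.
\item If $\phi_j:\Gamma\to\Gamma_j$ converge strongly, then $\kappa(\Gamma)\le\sup_j\kappa(\Gamma_j)$.
\item If $\Gamma$ is nonamenable and $\kappa(\Gamma)<\infty$, then $\kappa(\Gamma)$ is attained by a model consisting of transitive actions.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A model for $\Gamma$ restricts to a model for $H$. Conversely, suppose that $H$ has finite index and $(X_m)$ is a model for $H$. The induced sets $\Gamma\times_HX_m$ multiply both size and defect by $[\Gamma:H]$. The induced subspaces are asymptotically tempered by Remark \ref{rmk: basic}(1). An element $g$ fixes the point $[\gamma,x]$ exactly when $\gamma^{-1}g\gamma$ lies in $H$ and fixes $x$, so the fixed point condition persists.

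(2) Fix $\varepsilon>0$, finitely many $x\in\C[\Gamma]$, and finitely many $g\ne e$. For large $j$ we have $\|\lambda(\phi_j(x))\|<\|\lambda(x)\|+\varepsilon$. We also have $\phi_j(g)\ne e$, because $\|\lambda(g)-1\|>0$. Pull back along $\phi_j$ a sufficiently late term of a model attaining $\kappa(\Gamma_j)$, and diagonalize.

(3) Take a model attaining $\kappa(\Gamma)$. By nonamenability, $V_m$ eventually has no nonzero invariant vector, so $X_m$ has at most $d_m$ orbits. Orbits of size less than $\sqrt{N_m}$ therefore contain $o(N_m)$ points in total. Enumerate $\Gamma\setminus\{e\}$ as $g_1,g_2,\dots$, and for an orbit $O$ put $\Phi(O)=\sum_j2^{-j}|\mathrm{Fix}_O(g_j)|/|O|$. The average of $\Phi$, weighted by orbit size, tends to zero. So there are orbits $O_m$ with $|O_m|\ge\sqrt{N_m}$ and $\Phi(O_m)\to0$. The invariant subspace $V_m\cap\ell^2(O_m)$ has codimension at most $d_m$ in $\ell^2(O_m)$, and $\log N_m\le2\log|O_m|$.
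\end{proof}

\section{Proof of the Main Results}

Let $Y$ be a finite $\F$-set and $p$ a prime. The universal lift with fibre of exponent $p$ is
\[
Z=Y\times(\Z/p)^{E(Y)},\qquad s(y,S)=(sy,\,S+\delta_{(s,y)})\quad(s\in\{a,b\}).
\]
Let $\Pi$ be the permutation representation of $\F$ on $\ell^2(Z)$. For $g\in\F$ we have $g(y,S)=(gy,S+\gamma(g,y))$, where $\gamma(g,y)$ is the $1$-chain of the path from $y$ determined by $g$. This chain is supported on at most $|g|$ edges and has boundary $\delta_{gy}-\delta_y$. Since $\rho_\theta(g)\delta_y=\mathbf e_p(\theta\cdot\gamma(g,y))\delta_{gy}$, a uniformly random $\theta:E(Y)\to\Z/p$ satisfies
\begin{equation}\label{eqn: expectation}
\E\langle\rho_\theta(g)\delta_y,\delta_y\rangle=\langle\Pi(g)\delta_{(y,0)},\delta_{(y,0)}\rangle.
\end{equation}

For $y_0\in Y$ and $t\geq0$, let $P_{y_0,t}$ be the projection of $\ell^2(Z)$ onto the functions supported in the ball $B_t\cdot(y_0,0)$. The next lemma says that Haagerup's inequality survives on these balls up to a radius proportional to $|Y|$.

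\begin{lem}\label{lem: ball}
Let $(Y_m)$ be an optimal sequence and $R\ge1$ an integer. There is $\delta>0$ such that the following holds for all large $m$. For $Y=Y_m$, every prime $p$, every $y_0\in Y$, every $t\le\delta|Y|$, and all bounded operators $(A_g)_{g\in B_R}$ on a Hilbert space,
\[
\Big\|\sum_{g\in B_R}P_{y_0,t}\Pi(g)P_{y_0,t}\otimes A_g\Big\|\le6(R+1)^2\Big(\sum_{g\in B_R}\|A_g\|^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Put $n=|Y|$ and $f(g)=\|A_g\|$. The matrices $\Pi(g)$ have nonnegative entries. Replacing vector-valued functions on $Z$ by their pointwise norms, it therefore suffices to prove
\begin{equation}\label{eqn: goal}
\langle\Pi(f)\xi,\xi'\rangle\le6(R+1)^2\|f\|_2
\end{equation}
for nonnegative unit vectors $\xi,\xi'\in\ell^2(Z)$ supported in $B_t\cdot(y_0,0)$. We push $\xi$ and $\xi'$ down to $Y$, remembering only a sparse random sample of the chain $S$.

Fix $\eta\in(0,1)$ with $(1-\eta)^{R/2}\ge1/2$. For a chain $S$, let $\nu_S$ be the law of the random subset $\omega\subset\supp S$ that keeps each edge independently with probability $\eta$. These are product measures on the subsets of $E(Y)$. If $\supp S$ and $\supp S'$ differ in at most $R$ edges, then
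\begin{equation}\label{eqn: affinity}
\sum_\omega\sqrt{\nu_S(\omega)\nu_{S'}(\omega)}=(1-\eta)^{|\supp S\,\triangle\,\supp S'|/2}\ge\frac12.
\end{equation}
Define $\xi_\omega\in\ell^2(Y)$ by
\[
\xi_\omega(y)=\Big(\sum_S\nu_S(\omega)\,\xi(y,S)^2\Big)^{1/2},
\]
and define $\xi'_\omega$ likewise. Then $\sum_\omega\|\xi_\omega\|^2=\sum_\omega\|\xi'_\omega\|^2=1$.

Let $g\in B_R$. For fixed $y$, the map $S\mapsto S'=S+\gamma(g,y)$ is a bijection, so Cauchy--Schwarz gives
\[
\xi_\omega(y)\,\xi'_\omega(gy)\ge\sum_S\sqrt{\nu_S(\omega)\nu_{S'}(\omega)}\;\xi(y,S)\,\xi'(gy,S').
\]
Sum over $\omega$ and $y$, apply (\ref{eqn: affinity}), and then sum against $f(g)$. With $\rho$ the permutation representation on $\ell^2(Y)$, we obtain
\[
\langle\Pi(f)\xi,\xi'\rangle\le2\sum_\omega\langle\rho(f)\xi_\omega,\xi'_\omega\rangle.
\]
Let $\rho^\circ$ be the restriction of $\rho$ to $\ell_0^2(Y)$, and let $u$ be the constant function $n^{-1/2}$. As $\rho(f)u=\|f\|_1u$, another application of Cauchy--Schwarz yields
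\begin{equation}\label{eqn: split}
\langle\Pi(f)\xi,\xi'\rangle\le2\|\rho^\circ(f)\|+2\|f\|_1\Big(\sum_\omega\langle\xi_\omega,u\rangle^2\Big)^{1/2}.
\end{equation}

To bound the last term, we show that the sample $\omega$ confines $y$ to a small part of $Y$. Fix an integer $r\ge1$. Let $W_\omega\subset Y$ be the set of vertices within distance $r$ of $y_0$ or of an endpoint of an edge in $\omega$. If $\xi_\omega\ne0$, then $|\omega|\le t$, and so $|W_\omega|\le(2t+1)5^r$.

Let $(y,S)\in B_t\cdot(y_0,0)$. We claim that
\begin{equation}\label{eqn: predict}
\nu_S\{\omega:y\notin W_\omega\}\le(1-\eta)^r.
\end{equation}
This is clear if $y$ is within distance $r$ of $y_0$, so assume it is not. The boundary $\partial S=\delta_y-\delta_{y_0}$ sums to zero in $\Z/p$ over each connected component of the graph with vertex set $Y$ and edge set $\supp S$. Hence $\supp S$ contains a simple path from $y$ to $y_0$, and this path has more than $r$ edges. If $y\notin W_\omega$, none of its first $r$ edges belongs to $\omega$. This proves (\ref{eqn: predict}).

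By (\ref{eqn: predict}), $\sum_\omega\|1_{Y\setminus W_\omega}\xi_\omega\|^2\le(1-\eta)^r$. Also
\[
\langle\xi_\omega,u\rangle\le(|W_\omega|/n)^{1/2}\|\xi_\omega\|+\|1_{Y\setminus W_\omega}\xi_\omega\|.
\]
Consequently
\[
\Big(\sum_\omega\langle\xi_\omega,u\rangle^2\Big)^{1/2}\le\Big(\frac{(2t+1)5^r}{n}\Big)^{1/2}+(1-\eta)^{r/2}.
\]
Choose first $r$ and then $\delta$, in terms of $R$ only, so that the right side is at most $|B_R|^{-1/2}$ whenever $t\le\delta n$ and $n$ is large. The last term in (\ref{eqn: split}) is then at most $2\|f\|_2$.

Finally, the seminorms $f\mapsto\|\rho^\circ(f)\|$ are equicontinuous on the finite-dimensional space $\ell^2(B_R)$. By optimality and Theorem \ref{thm: known}(2), for large $m$ we have $\|\rho^\circ(f)\|\le2(R+1)^2\|f\|_2$ for all $f\in\ell^2(B_R)$ simultaneously. Now (\ref{eqn: split}) gives (\ref{eqn: goal}).
\end{proof}

\begin{prop}\label{prop: twist}
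For $1\le i\le k$, let $(Y_{m,i})_m$ be an optimal sequence with $|Y_{m,i}|=n_m$. Let $p_m$ be any primes, and let $\theta_i:E(Y_{m,i})\to\Z/p_m$ be independent and uniformly random. For every $x\in\C[\F^k]$ and $\varepsilon>0$ there is $c>0$ such that, for all large $m$,
\[
\Prob\big(\|(\rho_{\theta_1}\otimes\cdots\otimes\rho_{\theta_k})(x)\|\ge\|\lambda(x)\|+\varepsilon\big)\le e^{-cn_m}.
\]
\end{prop}

\begin{proof}
Write $\pi=\bigotimes_i\rho_{\theta_i}$, $n=n_m$, and $\beta=\|\lambda(x)\|$. Let $x$ be supported in $B_{R_0}^k$, with $R_0\ge1$ an integer. Choose $j$ so large that, with $R=2jR_0$,
\[
(6(R+1)^2)^k\beta^{2j}\le e^{-1}(\beta+\varepsilon)^{2j}.
\]
The element $h=(x^\ast x)^j$ is supported in $B_R^k$, and $\|h\|_2\le\|\lambda(h)\|=\beta^{2j}$. Take $\delta$ as in Lemma \ref{lem: ball}, valid for this $R$ and all $k$ sequences, and put $L=\lfloor\delta n/R\rfloor$.

Let $\Pi$ now denote the tensor product of the permutation representations on the $k$ universal lifts. For $y=(y_i)\in\prod_iY_{m,i}$, put $P_y=\bigotimes_iP_{y_i,RL}$ and $\Omega_y=\bigotimes_i\delta_{(y_i,0)}$. Applying Lemma \ref{lem: ball} to one tensor factor at a time gives, for large $m$,
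\[
\|P_y\Pi(h)P_y\|\le(6(R+1)^2)^k\|h\|_2\le e^{-1}(\beta+\varepsilon)^{2j}.
\]
The vectors $\Pi(h)^l\Omega_y$ with $0\le l\le L$ lie in the range of $P_y$. By (\ref{eqn: expectation}) and independence,
\[
\E\|\pi(x)\|^{2jL}\le\E\Tr\pi(h^L)=\sum_y\langle(P_y\Pi(h)P_y)^L\Omega_y,\Omega_y\rangle\le n^ke^{-L}(\beta+\varepsilon)^{2jL}.
\]
By Markov's inequality, the probability in the statement is at most $n^ke^{-L}$. So $c=\delta/(2R)$ works.
\end{proof}

We can now build the model for $\F^k$.

\begin{prop}\label{prop: product}
For $k\ge2$, $\kappa(\F^k)\le k-2$.
\end{prop}

\begin{proof}
Let $Y=Y_m$ be as in Theorem \ref{thm: known}(1). All objects below depend on $m$, which tends to infinity.

\smallskip
\emph{Step 1: cyclic lifts.} Choose a prime $q$ with $e^{m/\log m}\le q\le2e^{m/\log m}$. Let $\varphi_1,\dots,\varphi_k:E(Y)\to\Z/q$ be independent and uniformly random. For $\mathbf j\in(\Z/q)^k$ put
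\[
\tau_{\mathbf j}=\rho_{j_1\varphi_1}\otimes\cdots\otimes\rho_{j_k\varphi_k},
\]
a representation of dimension $m^k$. If no $j_i$ is zero, then $(j_i\varphi_i)_i$ is again uniformly distributed. There are at most $q^k=e^{o(m)}$ such $\mathbf j$. By Proposition \ref{prop: twist}, a union bound and Remark \ref{rmk: basic}(3), we can fix the $\varphi_i$ so that
\begin{equation}\label{eqn: first}
\bigoplus_{j_1,\dots,j_k\ne0}\tau_{\mathbf j}\quad\text{is asymptotically tempered.}
\end{equation}
Put $Y^{(i)}=Y\times_{\varphi_i}\Z/q$. By (\ref{eqn: fourier}), $\ell_0^2(Y^{(i)})\cong\ell_0^2(Y)\oplus\bigoplus_{j\ne0}\rho_{j\varphi_i}$. Restricting (\ref{eqn: first}) to the $i$th factor of $\F^k$ shows that the sets $Y^{(i)}$ form an optimal sequence. They have $mq$ points.

\smallskip
\emph{Step 2: a shared fibre.} By Theorem \ref{thm: known}(4) there is a prime $p\le q^{C_0}$ that is a primitive root modulo $q$. Note that $\log p=o(m)$. The ring
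\[
A=(\Z/p)[z]/(1+z+\cdots+z^{q-1})
\]
is a field with $p^{q-1}$ elements. The class $\zeta$ of $z$ has order $q$, and its powers span $A$ over $\Z/p$. Let $u_1,\dots,u_k:E(Y)\to A$ be independent and uniformly random, and define
\[
c_i:E(Y^{(i)})\to A,\qquad c_i(s,(y,l))=\zeta^lu_i(s,y).
\]
Put $\widetilde X=Y^{(1)}\times\cdots\times Y^{(k)}\times A$. Let the generator $s\in\{a,b\}$ of the $i$th factor of $\F^k$ act by
\[
(w_1,\dots,w_k;v)\mapsto(w_1,\dots,sw_i,\dots,w_k;\,v+c_i(s,w_i)).
\]
Generators of different factors commute, since $A$ is abelian and $c_i$ depends only on $w_i$. So this is an action of $\F^k$. Fourier analysis in $v$, as in (\ref{eqn: fourier}), gives
\begin{equation}\label{eqn: decomposition}
\ell^2(\widetilde X)\cong\bigoplus_{\mathbf j\in(\Z/q)^k}\tau_{\mathbf j}\ \oplus\ \bigoplus_{0\ne\chi\in\Hom(A,\Z/p)}\rho_{\chi\circ c_1}\otimes\cdots\otimes\rho_{\chi\circ c_k}.
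\end{equation}
The first sum is the space of functions independent of $v$. Call the second sum $\mathcal K$.

Fix $\chi\ne0$. The linear map $A\to(\Z/p)^q$ given by $u\mapsto(\chi(\zeta^lu))_{l\in\Z/q}$ is injective. Indeed, if $u$ is in its kernel, then $\chi$ vanishes on the ideal $Au$ of the field $A$, so $u=0$. Hence its image has index $p$. As $|E(Y)|=2m$, the tuple $(\chi\circ c_i)_i$ is uniformly distributed on a subgroup of index $p^{2km}$ in $\prod_i(\Z/p)^{E(Y^{(i)})}$. Every event is therefore at most $p^{2km}$ times as likely for this tuple as for a uniformly random one.

Apply Proposition \ref{prop: twist} to the sets $Y^{(i)}$ and sum over $\chi$. For each $x\in\C[\F^k]$ and $\varepsilon>0$ we find $c>0$ such that, for large $m$, the norm of $x$ on $\mathcal K$ is at least $\|\lambda(x)\|+\varepsilon$ with probability at most
\[
p^{q-1}\,p^{2km}\,e^{-cmq}.
\]
This tends to zero, because $\log p=o(m)$ and $m=o(q)$. By Remark \ref{rmk: basic}(3), we can fix the $u_i$ so that $\mathcal K$ is asymptotically tempered.

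\smallskip
\emph{Step 3: the quotient.} The permutation
\[
\sigma\big((y_1,l_1),\dots,(y_k,l_k);v\big)=\big((y_1,l_1+1),\dots,(y_k,l_k+1);\zeta v\big)
\]
generates a free action of $\Z/q$ on $\widetilde X$. It commutes with $\F^k$, because $c_i(s,(y,l+1))=\zeta c_i(s,(y,l))$. Let $X=\widetilde X/\langle\sigma\rangle$, an $\F^k$-set of size
\[
N=m^kq^{k-1}p^{q-1}.
\]
It maps equivariantly onto $Y^k$ with fibres of equal size, so each $g\ne e$ fixes $o(N)$ points.

The representation $\ell^2(X)$ is the space of $\sigma$-invariant vectors in $\ell^2(\widetilde X)$. In (\ref{eqn: decomposition}), $\sigma$ preserves $\mathcal K$ and acts on $\tau_{\mathbf j}$ by the scalar $\mathbf e_q(j_1+\cdots+j_k)$. Thus
\[
\ell^2(X)\cong\mathcal K^\sigma\oplus\bigoplus_{j_1+\cdots+j_k=0}\tau_{\mathbf j}.
\]
Remove the summands $\tau_{\mathbf j}$ for which some $j_i$ vanishes. What remains is asymptotically tempered, by (\ref{eqn: first}) and Step 2. We have removed at most $kq^{k-2}$ summands, each of dimension $m^k$. Since $q\le2\log N$ for large $m$, and $m=q^{o(1)}$, the defect is at most
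\[
km^kq^{k-2}\le(\log N)^{k-2+o(1)}.\qedhere
\]
\end{proof}

\begin{rmk}
For $\F\times\F$, the construction has defect at most $2m^2\le(\log\log N)^{2+o(1)}$.
\end{rmk}

The lower bound comes from showing that an action with few outliers must contain a large abelian fibre, much as in Step 2.

\begin{proof}[Proof of Theorem \ref{thm: lower}]
Let $G_i$ be the $i$th factor of $\F^k$. Let $t$ be the maximum over $i$ of the number of eigenvalues of $\mu_i$ in $[9/10,1]$. We may assume $t\le(\log N)^{k-2}$.

Each $G_i$ has at most $t$ orbits in $X$. So there is a point $x$ whose $\F^k$-orbit has size at least $N/t$. As $G_i$ is normal, the $G_i$-orbits inside this orbit have equal size. Hence $|G_ix|\ge N/t^2$ for every $i$.

The group $G_1\times\cdots\times G_{k-2}$ permutes the $G_k$-orbits. Let $D$ be the stabilizer in this group of the orbit $G_kx$; it has index at most $t$. For $i\le k-2$, let $H_i$ be the projection of $D$ to $G_i$, and put $r_i=[G_i:H_i]$. Since $D\le\prod_iH_i$,
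\begin{equation}\label{eqn: indices}
r_1r_2\cdots r_{k-2}\le t.
\end{equation}
It now suffices to show that $r_i\ge\frac13\log N$ for each $i\le k-2$.

Fix such an $i$. Let $K$ be the stabilizer of $x$ in $G_i$, and let $C$ be the stabilizer in $H_i$ of the orbit $G_{k-1}x$. We have $K\le D$, so $K\le C\le H_i$. Also $[H_i:C]\le t$. We claim that
\begin{equation}\label{eqn: central}
hch^{-1}x=cx\qquad(h\in H_i,\ c\in C).
\end{equation}
By the definition of $D$, there is $g\in\F^k$ fixing $x$ whose $i$th coordinate is $h$ and whose $(k-1)$st coordinate is trivial. Write $cx=c'x$ with $c'\in G_{k-1}$. Then $g$ commutes with $c'$, so
\[
hch^{-1}x=gcg^{-1}x=gcx=gc'x=c'x=cx.
\]

By (\ref{eqn: central}), $K$ is normal in $H_i$, and $C/K$ is central in $Q=H_i/K$. Moreover $|Q|=|G_ix|/r_i\ge N/t^3$. Theorem \ref{thm: known}(5) shows that $Q$ has at least $Nt^{-4-\log_2t}$ one-dimensional characters. Regarding these as characters of $H_i$, we have
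\[
\ell^2(X)\supset\ell^2(G_ix)\cong\Ind_{H_i}^{G_i}\ell^2(Q)\supset\bigoplus_\chi\Ind_{H_i}^{G_i}\chi.
\]

Choose coset representatives $T$ for $G_i/H_i$ using a spanning tree of the Schreier graph. For $s\in\{a_i,b_i\}$ and $w\in T$, write $sw=w'h(s,w)$ with $w'\in T$ and $h(s,w)\in H_i$. The $r_i-1$ tree edges give $h(s,w)=e$, so at most $r_i+1$ of these elements are nontrivial. In $\Ind\chi$, the sum of the basis vectors indexed by $T$ has Rayleigh quotient for $\mu_i$ equal to the average of the numbers $\operatorname{Re}\chi(h(s,w))$.

Divide the circle into $15$ equal arcs. By the pigeonhole principle, there is a family containing a proportion at least $15^{-r_i-1}$ of the characters, such that for each $(s,w)$ all the values $\chi(h(s,w))$ lie in one arc. Divide the members of this family by a fixed member. This gives equally many characters with $\operatorname{Re}\chi(h(s,w))\ge\cos(2\pi/15)>9/10$ for all $s,w$. Each of them contributes an eigenvalue of $\mu_i$ in $[9/10,1]$. Hence $t\ge Nt^{-4-\log_2t}15^{-r_i-1}$, that is,
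\[
(r_i+1)\log15\ge\log N-(5+\log_2t)\log t.
\]
The last term is $O_k((\log\log N)^2)$, and $\log15<3$. So $r_i\ge\frac13\log N$ for large $N$, and (\ref{eqn: indices}) completes the proof.
\end{proof}

It remains to pass from products of free groups to right-angled Artin groups. For subgroups $H_1,\dots,H_r$ of a group $G$, write
\[
G[H_1,\dots,H_r]=\langle G,t_1,\dots,t_r\mid t_vh=ht_v\text{ for }h\in H_v,\ 1\le v\le r\rangle.
\]
A subgroup is \emph{separable} if it is an intersection of finite index subgroups. The case $r=1$ of the next lemma is contained in \cite[Lemma 2.3]{GKMP}.

\begin{lem}\label{lem: reduction}
If $H_1,\dots,H_r\le G$ are separable, then there are finitely generated virtually free groups $U_m$ and strongly convergent homomorphisms $G[H_1,\dots,H_r]\to U_m\times G$.
\end{lem}

\begin{proof}
By separability there are finite quotients $q_m:G\to G_m$ such that, for each $v$ and each $g\notin H_v$, we have $q_m(g)\notin q_m(H_v)$ for large $m$. The group $U_m=G_m[q_m(H_1),\dots,q_m(H_r)]$ is the fundamental group of a finite graph of finite groups, so it is virtually free. Note that
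\[
U_m\times G=(G_m\times G)[q_m(H_1)\times G,\dots,q_m(H_r)\times G].
\]
Define homomorphisms by $g\mapsto(q_m(g),g)$ for $g\in G$ and $t_v\mapsto(t_v,e)$.

We recall a description of the reduced algebra of $G[H_1,\dots,H_r]$, valid for any group $G$ and any subgroups. Put $A=C_r^\ast(G)$ and $D_v=C_r^\ast(H_v)$, with canonical expectations $E_v:A\to D_v$. Let $(s_v)$ be the $A$-valued semicircular family with covariance $\eta_{vw}=\delta_{vw}E_v$. Then $C^\ast(A,s_1,\dots,s_r)$ is the reduced free product over $A$ of the algebras $A\ast_{D_v}(D_v\otimes C[-2,2])$, where $C[-2,2]$ carries the semicircle law (\cite{Shl}; see also \cite[Theorem 2.2]{GKMP} and \cite[Chapter 4]{BO}). Fix a continuous map $f:[-2,2]\to\T$ carrying the semicircle law to Haar measure. Then $A$ and the unitaries $t_v=f(s_v)$ generate $C_r^\ast(G[H_1,\dots,H_r])$.

Apply this description to $A_\infty=C_r^\ast(G)$ and to $A_m=C_r^\ast(G_m\times G)$, with the subgroups above. Take the tuples $\mathbf x_\infty=(\lambda(g))_{g\in G}$ and $\mathbf x_m=(\lambda(q_m(g),g))_{g\in G}$. By Fell absorption, $\lambda(g)\mapsto\lambda(q_m(g),g)$ extends to an isometric embedding $\iota_m:A_\infty\to A_m$. For each $z\in\C[G]$, the choice of $q_m$ gives $\eta_{m,vw}(\iota_m(z))=\iota_m(\eta_{\infty,vw}(z))$ for large $m$. So the hypothesis of Theorem \ref{thm: toeplitz} holds. Its conclusion, together with uniform approximation of $f$ by polynomials, proves the lemma.
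\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Write $A_\Lambda$ for the right-angled Artin group of a finite graph $\Lambda$. We claim that if $\Lambda$ is $k$-colourable, then $A_\Lambda$ has strongly convergent homomorphisms to products of $k$ finitely generated virtually free groups. For $k=1$ the group $A_\Lambda$ is itself free.

For $k>1$, let $\{v_1,\dots,v_r\}$ be a colour class and let $G$ be the subgroup generated by the other vertices. Let $H_j\le G$ be generated by the neighbours of $v_j$. Then $A_\Lambda=G[H_1,\dots,H_r]$. Each $H_j$ is a retract of the residually finite group $G$, hence separable. The claim follows from Lemma \ref{lem: reduction}, the inductive hypothesis for $G$, Theorem \ref{thm: known}(3), and a diagonal argument.

A product of $k$ finitely generated virtually free groups has a finite index subgroup that embeds in $\F^k$. For $k\ge2$, its defect exponent is therefore at most $k-2$, by Proposition \ref{prop: product} and Lemma \ref{lem: permanence}(1). Parts (2) and (1) of that lemma now give $\kappa(A_\Lambda)\le k-2$ and then $\kappa(\Gamma)\le k-2$.

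For the equality we may assume $k\ge3$. In any permutation model for $\F^k$, each $\mu_i$ eventually has norm less than $9/10$ on $V_m$. It then has at most $d_m$ eigenvalues in $[9/10,1]$. Theorem \ref{thm: lower} gives $d_m\ge(\frac13\log N_m)^{k-2}$ for large $m$. Thus $\kappa(\F^k)\ge k-2$, and the same holds for every group containing $\F^k$. Finally, $\F^k$ is the right-angled Artin group of a complete $k$-partite graph.
\end{proof}

\begin{proof}[Proof of Corollary \ref{col: covers}]
Let $\Gamma=\pi_1(M)$. By Lemma \ref{lem: permanence}(3) there is a transitive model $(X_m)$ with $d_m\le(\log N_m)^{\kappa+o(1)}$. The covers $M_m=\Gamma\backslash(\widetilde M\times X_m)$ are connected and have degree $N_m$. The fixed point condition says that they Benjamini--Schramm converge to $\widetilde M$.

For a unitary representation $\pi$ of $\Gamma$, let $\Delta_\pi$ be the Laplacian on the associated flat bundle over $M$. The Laplacian of $M_m$ is $\Delta_{V_m}\oplus\Delta_{V_m^\perp}$. Let $H(x,y)$ be the heat kernel of $\widetilde M$ at time $1$, and let $\mathcal D\subset\widetilde M$ be a bounded measurable fundamental domain. Restriction of equivariant functions to $\mathcal D$ gives
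\[
e^{-\Delta_\pi}\cong\sum_{\gamma\in\Gamma}K_\gamma\otimes\pi(\gamma),
\]
where $K_\gamma$ is the compact operator on $L^2(\mathcal D)$ with kernel $H(x,\gamma y)$. The Gaussian upper bound for $H$ \cite{CLY} and the at most exponential growth of $\Gamma$ imply $\sum_\gamma\|K_\gamma\|<\infty$. So the sum is approximated, uniformly in $\pi$, by finite sums with finite rank coefficients. By Remark \ref{rmk: basic}(1),
\[
\limsup_m\|e^{-\Delta_{V_m}}\|\le\|e^{-\Delta_\lambda}\|=e^{-\lambda_0(\widetilde M)}.
\]
Hence $\Delta_{V_m}$ has no eigenvalue below $\lambda_0(\widetilde M)-\varepsilon_m$, for some $\varepsilon_m\to0$.

For the representation $\pi$ on $V_m^\perp$, positivity of $H$ gives
\[
\Tr e^{-\Delta_\pi}=\int_{\mathcal D}\sum_\gamma H(x,\gamma x)\Tr\pi(\gamma)\,dx\le d_m\Tr e^{-\Delta_M}.
\]
So $\Delta_{V_m^\perp}$ has at most $d_m\,e^{\lambda_0(\widetilde M)}\Tr e^{-\Delta_M}$ eigenvalues below $\lambda_0(\widetilde M)$. Since $\vol M_m=N_m\vol M$, the result follows.
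\end{proof}

\begin{proof}[Proof of Corollary \ref{col: hyperbolic}]
By \cite{BHW,HW1} and Theorem \ref{thm: main}, the nonamenable group $\pi_1(M)$ has finite defect exponent. Apply Corollary \ref{col: covers}, using $\lambda_0(\mathbb H^n)=(n-1)^2/4$.
\end{proof}

\end{document}
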